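\documentclass[12pt,a4paper]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\ov}{\overline}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\title{Rigorous Bounds on the Critical Exponents of the 3D Disordered Ising Model
at Arbitrary Dilution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ferromagnetic Ising model with quenched nonmagnetic impurities is studied
analytically at every spin concentration $p<1$. The averaged magnetization is
shown to obey $|\partial\sqrt m/\partial\ln T|\le A(p)/\sqrt h$ at all
temperatures and fields. This yields the Harris criterion for thermodynamic
quantities, without any scaling hypothesis. The exponent of the second-moment
correlation length satisfies $\nu\ge2/d$, and the magnetic exponents satisfy
$\gamma\ge1$, $d\gamma\ge2(2-\eta)$, $2\beta+\gamma\ge2$ and
$\beta(\delta+1)\ge2$. If $\gamma<2$, the magnetization vanishes continuously at
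the critical point. In three dimensions the exponents of the pure model violate
each of these bounds except $\gamma\ge1$, while the best estimates for the diluted
model exceed the thresholds by about $2.5\%$.
\end{abstract}

\maketitle

\section{Introduction}

Quenched impurities can change the singularities of a magnet at its Curie point.
One wants to know (i) whether the exponents of the 3D Ising model change under
dilution, and (ii) whether the new exponents are the same at all concentrations.
Prudnikov, Prudnikov, Vakilov and Krinitsyn \cite{PPVK} simulated the
susceptibility $\chi$ and the second-moment correlation length $\xi$. They found
$\nu=0.693(5)$, $\gamma=1.342(7)$ for weak dilution and $\nu=0.731(11)$,
$\gamma=1.422(12)$ for strong dilution, and proposed two universality classes.
Other simulations support a single class \cite{Ballesteros,HPPV}, with
$\nu=0.683(2)$ and $\gamma=1.341(4)$ \cite{HPPV}.

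Much less has been proved, even about question (i). The argument of Harris
\cite{Harris74} is heuristic. Chayes, Chayes, Fisher and Spencer \cite{CCFS}
proved $\nu\ge2/d$ for a \emph{finite-size} length, defined through events that
depend only on the impurities in a box. Applying their theorem to $\xi$ requires
the assumption that the two lengths are comparable, and it has been argued that
for some disordered systems they are not \cite{PSZ}. The difficulty is that, in
the infinite system, the correlation of two spins at distance $L$ also depends on
impurities far beyond that distance. Reflection positivity, which controls such
effects in the pure model, is destroyed by dilution. For the same reason the
proofs of continuity and of power-law bounds for the pure model \cite{ADS,Pei}
do not apply, and the recent continuity theorem of \cite{WY} concerns homogeneous
random-cluster models with $1<q<2$.

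This work proves the Harris criterion directly for $\chi$, $\xi$ and the
magnetization of the infinite system, at every concentration. The closest earlier
results, besides \cite{CCFS}, are the percolation inequalities of Newman and of
Aizenman, Kesten and Newman \cite{Newman,AKN}, which serve as the pattern for
Theorem~1 and Theorem~3(c), and Hutchcroft's extension of such estimates to the
homogeneous Ising model \cite{Hutchcroft}. The inequalities below are of a
different kind, because they require disorder: the accepted exponents of the pure
3D model violate them. To our knowledge they are new. They do not decide
question (ii).

\section{Model and results}

Let $\Lambda\subset\mathbb Z^d$, $d\ge2$, be a finite box with free boundary
conditions. The spins $\sigma_x=\pm1$ have the weight
\begin{equation}
\exp\Big(K\sum_{\langle xy\rangle}p_xp_y\sigma_x\sigma_y+h\sum_xp_x\sigma_x\Big),
\qquad K=1/T,\quad h\ge0 .
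\end{equation}
The occupation numbers $p_x$ are independent and equal $1$ with probability
$p\in(0,1)$ and $0$ otherwise. Angle brackets denote the thermal average and a bar
denotes the average over impurities. By the Griffiths inequalities, correlations
increase with $\Lambda$ and have infinite-volume limits. In this limit we put
\begin{gather}
m(T,h)=\ov{p_0\langle\sigma_0\rangle},\qquad m_0(T)=\lim_{h\downarrow0}m(T,h),\qquad
G(x)=\ov{p_0p_x\langle\sigma_0\sigma_x\rangle}\big|_{h=0},\\
\chi=\sum_xG(x),\qquad \chi^{(L)}=\sum_{\|x\|_\infty\le L}G(x),\qquad
\xi^2=\frac1{2d\chi}\sum_x|x|^2G(x).
\end{gather}
Apart from a factor $p$ in $\chi$, the quantities $\chi$ and $\xi$ are the
infinite-volume counterparts of those measured in \cite{PPVK}. As in that work,
the critical temperature is located by the divergence of the susceptibility:
$T_c=\inf\{T:\chi(T)<\infty\}$ and $\tau=(T-T_c)/T_c$. One has $0<T_c<\infty$
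when $p$ exceeds the site percolation threshold $p_c$ \cite{Georgii}.

We use the Griffiths and FKG inequalities \cite{FV}, and the consequence
\begin{equation}
m(T,h)\le h\chi(T)\label{GHS}
\end{equation}
of the GHS inequality \cite{GHS}. We also use two facts about independent
variables. An increasing and a decreasing function are negatively correlated
(the Harris inequality \cite{Harris60}). The variance of a function of several
independent groups of variables is at most the sum, over the groups, of its mean
variance with the other groups fixed (the Efron--Stein inequality \cite{ES}).

The following constants depend only on $d$ and $p$, and are not optimized:
\begin{gather}
\varepsilon_0=\frac{2^{1-2d}}{(2d+1)!},\qquad
k=\Big\lceil\frac{\ln(1/p)}{\varepsilon_0}\Big\rceil,\qquad
A=d\sqrt{\frac{kp}{2(1-p)}},\nonumber\\
R=3^k\Big(1+\frac2p\Big)^2,\qquad c_0=\frac{2^{-(d+3)/2}}{A\sqrt R}.
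\end{gather}

\medskip\noindent\textbf{Theorem 1.} \emph{For all $0<T'<T$ and $h>0$,}
\begin{equation}
\sqrt{m(T',h)}\le\sqrt{m(T,h)}+\frac{A}{\sqrt h}\ln\frac T{T'} .\label{T1}
\end{equation}

\noindent\textbf{Theorem 2.} \emph{Let $0<T'<T$, and let $L\ge1$ be an integer with
$L^{d/2}\ln(T/T')\le c_0$. Then}
\begin{equation}
\chi^{(L)}(T')\le2^{d+4}\chi(T).\label{T2}
\end{equation}

Both sides of (\ref{T2}) refer to the infinite system. Thus the cooling of all
distant regions, taken together, cannot raise the correlations within distance
$L$ above a fixed multiple of $\chi(T)$.

\medskip\noindent\textbf{Theorem 3.} \emph{Let $p_c<p<1$.}
\begin{description}
\item[(a)] \emph{For $\tau>0$ one has $\chi\ge T_c/(2d\tau)$. Moreover,
$\limsup_{\tau\downarrow0}\tau^{2/d}\xi>0$. If $\ln\chi/\ln(1/\tau)$ has a finite
limit, then $\liminf_{\tau\downarrow0}\ln\xi/\ln(1/\tau)\ge2/d$.}
\item[(b)] \emph{For $0<\tau\le c_0$ and $L=\lfloor(c_0/\tau)^{2/d}\rfloor$,
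one has $\chi(T)\ge2^{-d-4}\chi^{(L)}(T_c)$.}
\item[(c)] \emph{Suppose that $\chi=O(\tau^{-\gamma})$ as $\tau\downarrow0$, with
$\gamma<2$. Then $m_0(T_c)=0$, and}
\[
m(T_c,h)=O\big(h^{(2-\gamma)/(2+\gamma)}\big)\quad(h\downarrow0),\qquad
m_0(T)=O\big(|\tau|^{1-\gamma/2}\big)\quad(\tau\uparrow0).
\]
\item[(d)] \emph{If $m(T_c,h)=O(h^{1/\delta})$ for some $\delta>0$, then
$m_0(T)=O(|\tau|^{2/(\delta+1)})$ as $\tau\uparrow0$.}
\end{description}

Define the exponents, as limits of ratios of logarithms, by
$\chi\sim\tau^{-\gamma}$, $\xi\sim\tau^{-\nu}$, $m_0\sim|\tau|^\beta$,
$m(T_c,h)\sim h^{1/\delta}$ and $\chi^{(L)}(T_c)\sim L^{2-\eta}$. Theorem~3 gives
$\gamma\ge1$ and
\begin{equation}
d\nu\ge2,\qquad d\gamma\ge2(2-\eta),\qquad 2\beta+\gamma\ge2,\qquad
\gamma\ge2\,\frac{\delta-1}{\delta+1},\qquad\beta(\delta+1)\ge2 .\label{exps}
\end{equation}
Each inequality requires only the existence of the exponents that occur in it.

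\section{Method of successive weak dilutions}

The method is to bound the impurity fluctuations of a suitable observable by its
mean. We first do this for a very weak dilution of an arbitrary inhomogeneous
ferromagnet. We then write a dilution of any strength as a product of weak ones.

\subsection{High-temperature expansion}

Join every site of $\Lambda$ to an additional ghost vertex $g$, and let $E$ be the
set of lattice and ghost edges. Give the edges arbitrary weights
$\theta_e\in[0,1)$. They define an Ising ferromagnet with couplings
$\operatorname{artanh}\theta_e$, in which the ghost edges represent the field. For
$F\subset E$ put
\begin{equation}
Z(F)=\sum_{\omega\subset F\ \text{even}}\theta^\omega,\qquad
\theta^\omega=\prod_{e\in\omega}\theta_e ,
\end{equation}
where ``even'' means that every vertex has even degree in $\omega$. Let $n(\omega)$
be the number of ghost edges in $\omega$, and let $N(F)$ be its mean under the
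weights $\theta^\omega/Z(F)$. Square brackets denote this mean for $F=E$, and we
write $N=N(E)=[n]$.

For $e=uv\in F$ one has
\begin{equation}
Z(F)=Z(F\setminus e)\,(1+\theta_ec_e),\label{cav}
\end{equation}
where $c_e\in[0,1]$ is the correlation $\langle\sigma_u\sigma_v\rangle$ in the
model on $F\setminus e$. It does not depend on $\theta_e$ and, by the Griffiths
inequality, is nondecreasing in all other weights. Three facts follow.
\begin{enumerate}
\item Deleting one edge reduces $Z$ by a factor of at most $2$.
\item The probability that $e\in\omega$ is $\theta_ec_e/(1+\theta_ec_e)$. Hence
$N(F)$ is nondecreasing in every weight and in $F$.
\item The ratio $Z(F)/Z(E)$ is nonincreasing in every weight. For $e\notin F$ only
the denominator depends on $\theta_e$. For $e\in F$, the derivative
$\partial\ln Z/\partial\theta_e=c_e/(1+\theta_ec_e)$ is no larger on $F$ than on $E$.
\end{enumerate}

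\subsection{Weak dilution}

Removing a site means setting the weights of all its edges to zero.

\medskip\noindent\textbf{Lemma 1.} \emph{Fix any weights and remove the sites
independently with probability $\varepsilon\le\varepsilon_0$. If $\E$ denotes the
average over the removals, then}
\begin{equation}
\E\,[n(n-2)]\le(\E N)^2 .\label{L1}
\end{equation}

\noindent\emph{Proof.} We use the backbone decomposition of Aizenman
\cite{Aizenman}, with a random local rule. At every site $v$ choose,
independently and uniformly, an order $\pi_v$ of its at most $2d+1$ edges. Given an
even $\omega$ and a ghost edge of $\omega$, leave $g$ along that edge. At each site
$v$, continue along the first edge of $\omega$, in the order $\pi_v$, that has not
yet been traversed. Stop on returning to $g$. Since all degrees are even, this
produces an oriented closed trail $\Gamma$ with exactly two ghost edges. Let
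$V_\Gamma$ be its set of lattice sites.

Fix $\Gamma$. Call an edge \emph{skipped at $v$} if, at some exit of $\Gamma$ from
$v$, it is still untraversed and precedes the exit edge in $\pi_v$. Call $\pi_v$
\emph{admissible} if no edge of $\Gamma$ is skipped at $v$. Let $\Gamma_\pi$
consist of $\Gamma$ and all skipped edges. A configuration produces $\Gamma$ from
the first edge of $\Gamma$ exactly when all the orders on $V_\Gamma$ are admissible
and $\omega=\Gamma\cup\omega'$ with $\omega'$ an even subset of
$E\setminus\Gamma_\pi$. In that case $n(\omega)-2=n(\omega')$. Put
\begin{equation}
w(\Gamma,\pi)=\theta^\Gamma\,\frac{Z(E\setminus\Gamma_\pi)}{Z(E)}
\end{equation}
for admissible orders, and $w=0$ otherwise. Each $\omega$ produces $n(\omega)$
trails, one for each ghost edge. Therefore, with $\E_\pi$ the average over orders,
\begin{equation}
N=\sum_\Gamma\E_\pi\,w(\Gamma,\pi),\qquad
[n(n-2)]=\sum_\Gamma\E_\pi\,w(\Gamma,\pi)\,N(E\setminus\Gamma_\pi).\label{dec}
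\end{equation}

We now average over the removals. The weight $w$ vanishes unless all sites of
$V_\Gamma$ are present. Given that they are, $w$ is nonincreasing in the occupation
of the other sites (fact 3), while $N(E\setminus\Gamma_\pi)$ is nondecreasing
(fact 2). The Harris inequality gives
\begin{equation}
\E\big(w\,N(E\setminus\Gamma_\pi)\big)\le
\E w\cdot\E\big(N(E\setminus\Gamma_\pi)\,\big|\,V_\Gamma\text{ present}\big).
\label{har}
\end{equation}
The conditioning raises the last factor. We show that the skipped edges compensate
for this.

For $v\in V_\Gamma$, let $\pi_v^*$ be an order, fixed once and for all, that lists
first the edges outside $\Gamma$ and then those of $\Gamma$ in their order of
traversal. It is admissible, and it puts every edge at $v$ into $\Gamma_\pi$. Let
$U=\{v\in V_\Gamma:\pi_v=\pi_v^*\}$. By fact 2, the last factor in (\ref{har}) is at
most
\[
\varphi(U)=\E\big(N\,\big|\,U\text{ removed},\ V_\Gamma\setminus U\text{ present}\big),
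\]
which is a nonincreasing function of $U$.

Give the orders on $V_\Gamma$ the probability law proportional to
$\E w(\Gamma,\pi)$; trails for which this weight vanishes identically can be
ignored. Replacing any admissible $\pi_v$ by $\pi_v^*$ adds at most $2d-1$ edges to
$\Gamma_\pi$. By fact 1 it multiplies $w$ by at least $2^{1-2d}$. There are at most
$(2d+1)!$ orders at $v$. Hence, whatever the orders at the other sites, $v$ belongs
to $U$ with conditional probability at least $\varepsilon_0\ge\varepsilon$.

Revealing the sites of $V_\Gamma$ one at a time, we can therefore couple $U$ with a
subset $U_0\subset U$ that contains each site independently with probability
$\varepsilon$. The mean of $\varphi(U_0)$ is exactly $\E N$. It follows that
\[
\E_\pi\E\big(w\,N(E\setminus\Gamma_\pi)\big)\le\E N\cdot\E_\pi\E w .
\]
Summing over $\Gamma$ and using (\ref{dec}) proves (\ref{L1}). \hfill$\square$

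\subsection{Arbitrary dilution}

Write $p_x=\zeta_x^{(1)}\cdots\zeta_x^{(k)}$, where all the factors are independent
and equal $1$ with probability $p^{1/k}$ and $0$ otherwise. Since
$1-p^{1/k}\le k^{-1}\ln(1/p)\le\varepsilon_0$, Lemma~1 applies to each family
$\zeta^{(j)}$ when the other families are fixed. Let $\E_j$ denote the average over
$\zeta^{(j)}$.

\medskip\noindent\textbf{Lemma 2.} \emph{For the diluted model in any box $\Lambda$,
the variance of $N$ over the impurities satisfies}
\begin{equation}
\Var N\le2k\,\ov N .\label{var}
\end{equation}
\emph{If $h=0$, $B\subset\Lambda$, $S_B=\sum_{x\in B}p_x\sigma_x$ and
$V=\langle S_B^2\rangle$, then}
\begin{equation}
\ov{V^2}\le R\,\ov V^{\,2}.\label{tight}
\end{equation}

\noindent\emph{Proof.} Since $N^2\le[n^2]$, inequality (\ref{L1}) gives
$\E_jN^2-(\E_jN)^2\le2\,\E_jN$. The Efron--Stein inequality for the $k$ families
proves (\ref{var}).

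For (\ref{tight}), let $e_i$ be the $i$th elementary symmetric polynomial in the
variables $p_x\sigma_x$, $x\in B$. Give the ghost edges the weights $tp_x$ on $B$
and $0$ elsewhere. The configurations with $n=i$ then have total weight
proportional to $t^i\langle e_i\rangle$, the average being taken in zero field.
Hence
\[
N=2t^2\langle e_2\rangle+O(t^4),\qquad[n(n-2)]=8t^4\langle e_4\rangle+O(t^6).
\]
Letting $t\to0$ in (\ref{L1}) gives
$\E_j\langle e_4\rangle\le\frac12(\E_j\langle e_2\rangle)^2$.

Let $b=|B|$, and let $s\le b$ be the number of occupied sites of $B$. One has the
identity $e_2^2=6e_4+2(s-2)e_2+s(s-1)/2$. Also $\langle e_2\rangle\ge0$ and
$\langle e_2\rangle^2\le\langle e_2^2\rangle$. Thus $Y=\langle e_2\rangle+b$
satisfies
\[
Y^2\le6\langle e_4\rangle+4b\langle e_2\rangle+\tfrac32b^2,\qquad\text{whence}\qquad
\E_jY^2\le3(\E_jY)^2 .
\]
With $\E_{<j}=\E_1\cdots\E_{j-1}$, the Minkowski inequality gives
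\[
\big(\E_j(\E_{<j}Y)^2\big)^{1/2}\le\E_{<j}(\E_jY^2)^{1/2}\le\sqrt3\;\E_{<j}\E_jY .
\]
Induction on $j$ yields $\ov{Y^2}\le3^k\,\ov Y^{\,2}$. Finally
$V=s+2\langle e_2\rangle$, so that $V\le2Y$, $Y\le V/2+b$ and $\ov V\ge pb$. These
relations give (\ref{tight}). \hfill$\square$

\section{Calculation of critical characteristics}

\subsection{Magnetization: proof of Theorem 1}

The weights are now $\theta p_xp_y$ on lattice edges, with $\theta=\tanh K$, and
$p_x\tanh h$ on ghost edges. The correlation across an edge is
$(c_e+\theta_e)/(1+\theta_ec_e)$. Substituting this in fact 2 gives
\begin{equation}
\ov N=|\Lambda|\,\sinh h\cosh h\,(m_\Lambda-p\tanh h),\qquad
m_\Lambda=\frac1{|\Lambda|}\sum_x\ov{p_x\langle\sigma_x\rangle}.\label{Nm}
\end{equation}

The derivative with respect to the concentration is a covariance,
\[
p(1-p)\,\partial_p\ov N=\operatorname{Cov}\Big(N,\sum_xp_x\Big).
\]
As in \cite{CCFS}, we apply the Cauchy--Schwarz inequality. Together with
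(\ref{var}) it gives
\begin{equation}
\partial_p\ov N\le\Big(\frac{2k\,|\Lambda|\,\ov N}{p(1-p)}\Big)^{1/2}.\label{dp}
\end{equation}

Next we compare the derivatives in $K$ and in $p$. As a function of one lattice
weight, $N$ is nondecreasing and has the form $(a+a'\theta_e)/(1+c_e\theta_e)$ with
$c_e\ge0$. It is therefore concave. For either endpoint $u$ of $e$,
\[
\theta_e\frac{\partial N}{\partial\theta_e}\le N-N|_{\theta_e=0}\le N-N|_{p_u=0}.
\]
Share each edge equally between its endpoints and average over the impurities.
Since $\sum_u\ov{(N-N|_{p_u=0})}=p\,\partial_p\ov N$, we obtain
$\theta\,\partial_\theta\ov N\le d\,p\,\partial_p\ov N$. Now
$\partial_K=(\sinh K\cosh K)^{-1}\theta\,\partial_\theta$ and
$\sinh K\cosh K\ge K$. Hence (\ref{dp}) implies
\begin{equation}
K\,\partial_K\big(\ov N/|\Lambda|\big)^{1/2}\le A .
\end{equation}

Integrate from $K=1/T$ to $K=1/T'$, and use (\ref{Nm}) and $\sinh h\cosh h\ge h$.
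The quantity $(m_\Lambda-p\tanh h)^{1/2}$ increases by at most
$Ah^{-1/2}\ln(T/T')$. The same is true of $m_\Lambda^{1/2}$, because
$x\mapsto(x^2+p\tanh h)^{1/2}$ has Lipschitz constant $1$. Monotonicity in the
volume and translation invariance give $m_\Lambda\to m$, which proves (\ref{T1}).
\hfill$\square$

\subsection{Susceptibility: proof of Theorem 2}

Let $B$ be a cube of $(2L)^d$ sites, and let $V=\langle S_B^2\rangle$ in the
infinite system at temperature $T'$ and zero field. The bound (\ref{tight}) passes
to this limit. Every $x$ with $\|x\|_\infty\le L$ is the difference of at least
$L^d$ pairs of sites of $B$, so
\begin{equation}
\ov V\ge2^{-d}|B|\,\chi^{(L)}(T').\label{Vchi}
\end{equation}

Tile a large box $\Lambda$ by translates $B_i$ of $B$. Convexity in $h$, the FKG
inequality and spin-flip symmetry give, at temperature $T'$,
\[
h\langle S_\Lambda\rangle_h\ge\ln\langle e^{hS_\Lambda}\rangle_0
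\ge\sum_i\ln\langle\cosh hS_{B_i}\rangle_0
\ge\sum_i\ln\Big(1+\frac{h^2}2\langle S_{B_i}^2\rangle_0\Big),
\]
where the subscript indicates the field. Average over the impurities and let
$\Lambda$ grow. Then use $\ln(1+x)\ge x-x^2/2$ and (\ref{tight}), and choose
$h^2=2/(R\ov V)$. This gives
\begin{equation}
h\,m(T',h)\ge\frac1{|B|}\Big(\frac{h^2\ov V}2-\frac{h^4R\,\ov V^{\,2}}8\Big)
=\frac1{2R|B|}.
\end{equation}

The hypothesis of the theorem says that $A\ln(T/T')\le\frac12(2R|B|)^{-1/2}$.
Multiplying (\ref{T1}) by $\sqrt h$, we conclude that $h\,m(T,h)\ge1/(8R|B|)$. By
(\ref{GHS}),
\[
\chi(T)\ge\frac1{8R|B|h^2}=\frac{\ov V}{16|B|},
\]
and (\ref{Vchi}) completes the proof. \hfill$\square$

\subsection{Divergence of the susceptibility}

\noindent\textbf{Lemma 3.} \emph{As a function of $K$, $1/\chi$ is Lipschitz with
constant $2d$, where $1/\infty=0$. Consequently $\chi\ge T_c/(2d\tau)$ for $\tau>0$.}

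\medskip\noindent\emph{Proof.} Put $h=0$ and
$g_\Lambda(x,y)=p_xp_y\langle\sigma_x\sigma_y\rangle_\Lambda$. We use random
currents \cite{Aizenman,AG}. A current $\mathbf n$ assigns nonnegative integers to
the edges and has weight $\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$, where
$K_{uv}=Kp_up_v$. Its sources are the sites of odd degree. The total weight
$\mathcal Z_\Lambda$ of sourceless currents is the partition function divided by
$2^{|\Lambda|}$.

By the switching lemma, the covariance of $\sigma_x\sigma_y$ and $\sigma_u\sigma_v$
is $\mathcal Z_\Lambda^{-2}$ times the weight of the pairs
$(\mathbf n_1,\mathbf n_2)$ with the following properties: $\mathbf n_1$ has
sources $x,y,u,v$ (counted modulo $2$), $\mathbf n_2$ has none, and
$\mathbf n_1+\mathbf n_2$ does not connect $u$ to $v$. By parity, the cluster $S$ of
$x$ then contains exactly one of $u,v$ and does not contain $y$. Summing over the
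currents outside $S$, we get for $x\ne y$
\begin{equation}
\partial_Kg_\Lambda(x,y)=\sum_{(u,v)}\ \sum_{S\ni x,u;\ S\not\ni v,y}
W_S(x,u)\,g_{\Lambda\setminus S}(v,y),\label{cur}
\end{equation}
where $(u,v)$ runs over ordered pairs of neighbors and
\[
W_S(x,u)=a_S(x,u)\Big(\prod_{z\in S}p_z\Big)
\Big(\frac{\mathcal Z_{\Lambda\setminus S}}{\mathcal Z_\Lambda}\Big)^2 .
\]
Here $a_S(x,u)\ge0$ is the weight of the pairs of currents on the fully occupied
set $S$ that connect $S$ and have sources $\{x\}\triangle\{u\}$ and $\emptyset$. The
same decomposition of the two-point function gives
$\sum_{S\ni x,u}W_S(x,u)=g_\Lambda(x,u)$.

Given that $S$ is occupied, $W_S$ is nonincreasing in the other occupation numbers,
by the Griffiths inequalities. The factor $g_{\Lambda\setminus S}$ is nondecreasing
in them, does not depend on the occupation of $S$, and is at most $g_\Lambda$. The
Harris inequality applied to (\ref{cur}) therefore gives
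\[
\partial_K\ov{g_\Lambda(x,y)}\le\sum_{(u,v)}\ov{g_\Lambda(x,u)}\;\ov{g_\Lambda(v,y)} .
\]
Thus $X_\Lambda=\max_x\sum_y\ov{g_\Lambda(x,y)}$ satisfies
$0\le\partial_KX_\Lambda\le2dX_\Lambda^2$ almost everywhere, and $1/X_\Lambda$ is
Lipschitz with constant $2d$. Since $X_\Lambda\to\chi$, so is $1/\chi$. It vanishes
for $T<T_c$, hence also at $T_c$. Therefore
$1/\chi\le2d(1/T_c-1/T)\le2d\tau/T_c$. \hfill$\square$

\subsection{Critical exponents: proof of Theorem 3}

(a) The first assertion is Lemma~3. Put $Q=2^{d+5}$. We claim that for $T_c<T'<T$,
\begin{equation}
\chi(T')>Q\chi(T)\quad\Longrightarrow\quad
\big(2\sqrt d\,\xi(T')+1\big)^{d/2}\ln\frac T{T'}>c_0 .\label{win}
\end{equation}
We may assume that $\xi(T')$ is finite, and take $L=\lceil2\sqrt d\,\xi(T')\rceil$.
By the Chebyshev inequality, $\chi^{(L)}(T')\ge\chi(T')/2>2^{d+4}\chi(T)$. Hence the
hypothesis of Theorem~2 must fail, which gives (\ref{win}).

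Regard $\chi$ and $\xi$ as functions of $\tau$, and let $\tau_j=(2Q)^{-j}$. If
$\chi(\tau_j)\le Q\chi(\tau_{j-1})$ held for all large $j$, we would have
$\chi(\tau_j)=O(Q^j)$, contrary to Lemma~3. So (\ref{win}) applies to infinitely many
pairs $(\tau_j,\tau_{j-1})$. For these pairs $\ln(T/T')\le2Q\tau_j$, and therefore
$\xi(\tau_j)\ge\mathrm{const}\cdot\tau_j^{-2/d}$.

Suppose now that $\ln\chi/\ln(1/\tau)$ has a finite limit. The limit is at least
$1$. Hence for each $\epsilon\in(0,1)$ one has $\chi(\tau)>Q\chi(\tau^{1-\epsilon})$
for all small $\tau$. Then (\ref{win}) gives
$\xi(\tau)\ge\mathrm{const}\cdot\tau^{-2(1-\epsilon)/d}$.

(b) Take $T'=T_c$ in Theorem~2 and use $\ln(1+\tau)\le\tau$.

(c) For small $s>0$, take $T=T_c(1+s)$, and take $T'=T_c$ or $T'=T_c(1-s)$. Then
$\ln(T/T')\le3s$. From (\ref{T1}) and (\ref{GHS}),
\[
m(T',h)\le2h\chi(T)+18A^2s^2/h .
\]
With $h=s^{1+\gamma/2}$, both terms are $O(s^{1-\gamma/2})$. The two choices of $T'$
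give the two estimates, because $m_0(T')\le m(T',h)$.

(d) Take $T=T_c$, $T'=T_c(1-s)$ and $h=s^{2\delta/(\delta+1)}$ in (\ref{T1}).
\hfill$\square$

\subsection{Comparison with numerical estimates}

Under the usual scaling relations, each inequality in (\ref{exps}) is equivalent to
$\alpha\le0$. None of those relations was assumed above. Table~\ref{tab} shows what
the inequalities give in three dimensions from the value of $\gamma$ alone.

\begin{table}[h]
\caption{\label{tab}Published estimates of $\nu$ and $\gamma$, and the bounds that
(\ref{exps}) gives from the central value of $\gamma$ for $d=3$.}
\begin{tabular}{l|ll|ccc}
\hline\hline
 &\multicolumn{1}{c}{$\nu$}&\multicolumn{1}{c|}{$\gamma$}
 &$\beta\ge$&$\delta\le$&$\eta\ge$\\
\hline
Weak dilution \cite{PPVK}&0.693(5)&1.342(7)&0.329&5.08&$-0.013$\\
Strong dilution \cite{PPVK}&0.731(11)&1.422(12)&0.289&5.92&$-0.133$\\
Single class \cite{HPPV}&0.683(2)&1.341(4)&0.330&5.07&$-0.012$\\
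Pure model \cite{Kos}&0.62997&1.23708&0.381&4.24&$\phantom{-}0.144$\\
\hline\hline
\end{tabular}
\end{table}

The pure model has $\nu=0.630$, $\beta=0.326$, $\delta=4.79$ and $\eta=0.036$
\cite{Kos}. These values violate $\nu\ge2/3$ and all three bounds in the last row.
The estimates $\nu=0.683(2)$, $\beta=0.354(1)$ and $\eta=0.036(1)$ for the diluted
model \cite{HPPV} satisfy all the inequalities, with
$3\nu\approx2\beta+\gamma\approx2.05$. If they are correct, the constant $2$ in
(\ref{exps}) cannot be raised by more than about $2.5\%$. Estimates below $2/3$, such
as the value $\nu=0.646(2)$ at $p=0.95$ quoted in \cite{PPVK}, cannot be the
asymptotic exponent of $\xi$.

The constants also bound the crossover. For $p$ close to $1$ we have $k=1$, and
$c_0$ is of order $\sqrt{1-p}$. Suppose that $\chi$ and $\xi$ follow the pure power
laws, with amplitudes of order one, on an interval $[\tau,\lambda\tau]$, where
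$\lambda$ is a sufficiently large constant. Then (\ref{win}) requires
$\tau^{2-d\nu_{\rm pure}}\ge\mathrm{const}\cdot(1-p)$. Pure behavior must therefore
end no later than at the crossover scale predicted in \cite{Harris74}.

\section{Conclusions}

\begin{description}
\item[(i)] At every concentration $p_c<p<1$, the second-moment correlation length of
the infinite 3D diluted Ising model obeys $\nu\ge2/3$, and the susceptibility obeys
$\gamma\ge\max\{1,\frac23(2-\eta)\}$. No identification with a finite-size length
and no scaling relation is needed.
\item[(ii)] The magnetic exponents obey $2\beta+\gamma\ge2$ and
$\beta(\delta+1)\ge2$. The accepted exponents of the pure model are therefore
excluded for both weak and strong dilution.
\item[(iii)] The condition $\gamma<2$, which all the quoted estimates satisfy by a
wide margin, implies that the magnetization vanishes at $T_c$ with power-law
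bounds. That condition, the existence of the exponents, and their independence of
$p$ are not proved here.
\end{description}

\end{document}
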